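\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fF}{\mathfrak{F}}

\begin{document}

\title[Stress-driven singularities in 3D]{Stress-driven singularities of the surface diffusion flow with elasticity in three dimensions}
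\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that elastic stress can drive a smooth solution of the three-dimensional surface diffusion flow with elasticity to a singularity in finite time. For isotropic surface energy and every isotropic material with Poisson ratio below $1/4$, we construct solutions in which the ligament between two voids ruptures at a point. Curvature and stress blow up at explicit rates, which depend on the Poisson ratio.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A stressed solid can lower its elastic energy by moving matter along its free surface. Surface tension resists this motion, and the competition between the two effects gives the instability of Asaro and Tiller \cite{AT} and Grinfeld \cite{Gr}. Its importance for the strength of materials comes from a feedback: matter leaves the places where the stress is high, and this raises the stress there further. A basic question about the model is whether the feedback can make the stress infinite in finite time.

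We study this question for a body $\Om\subset\R^3$ containing voids $F\subset\subset\Om$, with free energy
\[
\mathcal J(F)=\int_{\Om\setminus F}Q(E(u_F))\,dx+\mathcal H^2(\pa F),\qquad Q(E)=\tfrac12\,\C E:E .
\]
Here $E(u)$ is the symmetric gradient and $\C$ is the elasticity tensor. The displacement $u_F$ solves
\begin{equation}\label{lame}
\Div\C E(u_F)=0\ \text{ in }\Om\setminus\overline F,\qquad \C E(u_F)[\mathbf n_F]=0\ \text{ on }\pa F,\qquad u_F=w_0\ \text{ on }\pa\Om ,
\end{equation}
where $\mathbf n_F$ is the outer normal and the load $w_0$ does not depend on time. The voids move by
\begin{equation}\label{flow}
V_t=\Delta_{\pa F_t}\big(H_{F_t}-Q(E(u_{F_t}))\big),
\end{equation}
with $V_t$ the outer normal velocity and $H_{F_t}$ the sum of the principal curvatures.

For films, short time existence was obtained in \cite{FFLM} after adding a curvature regularization. Fusco, Julin and Morini treated \eqref{flow} itself, first in the plane \cite{FJM2} and then in three dimensions \cite{FJM3}. They proved short time existence and uniqueness of smooth solutions, and the asymptotic stability of strictly stable stationary sets. See also \cite{Ku} for a variational scheme in the plane. These works do not describe how a smooth solution may end. Planar computations \cite{SM,YS} show grooves that sharpen into cracks in finite time, and thin plates evolving by stress-driven surface diffusion were modelled by Norris \cite{No}. We are not aware of any proof that the elastic term causes a blow-up in \eqref{flow}.

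More is known when $w_0=0$. Embeddedness can then be lost while the surface stays smooth \cite{GI,MS}. Very recently Wheeler \cite{Wh} constructed the first curvature singularities of closed surfaces, realizing the conical pinch-off studied in \cite{BBW} with a profile obtained by interval arithmetic. That singularity is caused by surface tension, and no stress is present.

In this paper we construct singularities that are caused by the stress. We take an isotropic material, $\C E=\lambda(\operatorname{tr}E)I+2\mu E$ with $\mu>0$ and $3\lambda+2\mu>0$, and we assume $\lambda<\mu$. In terms of the Poisson ratio $\nu=\lambda/(2\lambda+2\mu)$ this means
\begin{equation}\label{beta}
-1<\nu<\tfrac14,\qquad\text{so that}\qquad \beta:=\tfrac23\big(\sqrt{\nu^2+3}-\nu\big)\in(1,2).
\end{equation}
Our main result, Theorem~\ref{main}, gives smooth embedded solutions of \eqref{flow} in a ball which exist up to a finite time $T$ and satisfy, as $t\uparrow T$,
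\[
\max_{\pa F_t}|B_{F_t}|\sim C_1(T-t)^{-\frac{2-\beta}4},\qquad
\max_{\pa F_t}Q(E(u_{F_t}))\sim C_2(T-t)^{-\frac{2-\beta}4}.
\]
Here $B_{F_t}$ is the second fundamental form and $C_1,C_2>0$. The set $F_t$ consists of two voids, and the ligament of solid between them ruptures at one point. Near that point the solid at time $T$ is asymptotic to the cusp $|x_3|<c\,(x_1^2+x_2^2)^{\beta/2}$. The rupture is asymptotically self-similar, and infinitely many profiles occur. The load may be taken to be a multiple of any smooth symmetric load outside a hyperplane. Each of the two surfaces stays bounded in $C^{1,\beta-1}$, a bound which would exclude curvature blow-up in the absence of elasticity, see Remark~\ref{rm:origin}.

We now explain the proof. A thin ligament $\{|x_3|<h\}$ is close to a state of plane stress, and \eqref{flow} formally becomes $\pa_th=\Delta(q-\Delta h)$, where $q$ is the energy density of a stretched plate of thickness $2h$. If $h=r^\beta$, the radial displacement is $r^\alpha$ with $\alpha^2+\alpha\beta+\nu\beta=1$. The terms $q$ and $\Delta h$ balance when $\beta=2\alpha$, which gives the exponent in \eqref{beta}. The main observation is that $\beta>1$ exactly when $\nu<1/4$. In that range the slope tends to zero at the singularity, so the plate model becomes more accurate as the rupture is approached.

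The regular steady state of the plate model oscillates around the singular one $r^\beta$, and we use this oscillation to obtain self-similar profiles by matching. This idea comes from the supercritical heat equation \cite{BQ,CRS}. The transversality that it requires is read off here from a Mellin--Barnes integral, and no numerical computation is used. We then compare the plate model with \eqref{lame} at all scales of the ligament at once, see Theorem~\ref{thm:thin}. The argument is a form of Saint-Venant's principle in the spirit of Toupin \cite{To}; for dimension reduction in a ligament in the scalar case see \cite{CNST}. Finally we correct the self-similar solution by a fixed point argument. As in \cite{CRS,St,Wh}, finitely many unstable modes are removed through the choice of the initial set. An additional difficulty is that the intensity of the stress at the rupture point depends on the whole moving boundary. We show that it converges at a power rate, and we include the size of the load among the unknowns.

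The plan of the paper is the following. Section~\ref{sec:prel} fixes the geometry, the norms and the plate model. In Section~\ref{sec:profile} we construct the profiles and solve the linearized equation. Section~\ref{sec:thin} contains the estimates for the elastic equilibrium, and in Section~\ref{sec:main} we state and prove the main theorem. Two parabolic lemmas are proved in the Appendix.

We close with what is left open. Our initial sets are specially chosen, and we make no claim about stability. For $\nu\geq1/4$ the slope no longer tends to zero and our argument does not apply. We also do not treat the crack-like grooves of \cite{SM,YS}, whose slopes are large.

\section{Preliminaries}\label{sec:prel}

We always assume \eqref{beta}, and we set $\alpha=\beta/2$ and $\omega=\sqrt{1-\alpha^2}$. Then
\begin{equation}\label{alpha}
3\alpha^2+2\nu\alpha=1,\qquad \beta(\alpha+\nu)=\omega^2 .
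\end{equation}
We also fix
\[
\theta=\min\big\{\tfrac{\beta-1}4,\,1-\tfrac\beta2\big\}>0,
\]
so that $\beta+\theta<2$. Multiplying $\C$ by a positive constant has the same effect on \eqref{flow} as multiplying $w_0$ by a constant. We may therefore assume $2\mu=1-\nu$. We write $f\ls g$ for $f\leq Cg$, and $f\approx g$ if $f\ls g\ls f$.

\subsection{Geometric preliminaries}
Write $x=(x',x_3)$ and $r=|x'|$, and let $B_R$ be the disc $\{r<R\}$ of $\R^2$. An object is \emph{radial} if it is invariant under the action of $O(2)$ on $x'$. It is \emph{symmetric} if it is also invariant under the reflection in $\{x_3=0\}$. Thus a symmetric vector field has the form $u_r(r,x_3)e_r+u_3(r,x_3)e_3$, with $u_r$ even and $u_3$ odd in $x_3$.

Fix a smooth, bounded, convex, radial open set $G\subset\{x_3>0\}$ whose boundary $\Sigma$ meets $\{x_3=0\}$ exactly in $\overline{B}_4$. We regard $B_4$ as a subset of both $\Sigma$ and $\R^2$. Let $\Om$ be a ball centered at the origin and containing $\overline G$. For $x\in\Sigma$ and small $\varsigma\geq0$ set
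\[
X(x,\varsigma)=x-s\,\mathbf n_G(x),\qquad\text{where}\quad \varsigma=\int_0^s(1-k_1\tau)(1-k_2\tau)\,d\tau
\]
and $k_1,k_2$ are the principal curvatures of $\Sigma$. Given a small radial function $h\geq0$ on $\Sigma$, remove from $G$ the layer $\{X(x,\varsigma):0<\varsigma\leq h(x)\}$. We denote by $F_h$ the union of the remaining set and its mirror image, and we put $D_h=\Om\setminus\overline{F_h}$. For $R\leq4$ the solid $D_h$ contains the ligament
\[
P_R=\{r<R,\ |x_3|<h(x')\}.
\]

Let $g_h$ and $J$ be the metric and the Jacobian induced by $x\mapsto X(x,h(x))$, and set $A=Jg_h^{-1}$. Our choice of $\varsigma$ gives $JV_t=-\pa_th$. Hence, for $h>0$, the flow \eqref{flow} reads
\begin{equation}\label{heq0}
\pa_th=\Div\big(A\nabla(Q-H)\big)\qquad\text{on }\Sigma,
\end{equation}
where $Q$ and $H$ are the pull-backs of $Q(E(u_{F_h}))$ and $H_{F_h}$. We use the identity
\[
\Div(A\nabla f)=\Delta f+\Div\Div\big(f(A-I)\big)-\Div(f\Div A)
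\]
and the fact that $H$ is affine in $\nabla^2h$, with principal part $\Delta h$ at $(h,\nabla h)=0$. Then \eqref{heq0} becomes
\begin{equation}\label{heq}
\pa_th+\Delta^2h=\Delta Q+\Div\Div\big(A_1[\nabla^2h]+QA_2+A_3\big)+\Div\big((H-Q)\Div A\big).
\end{equation}
The tensors $A$ and $A_i$ are smooth functions of $(x,h,\nabla h)$, and $A_1,A_2$ vanish at $(x,0,0)$. On $B_4$ they depend only on $\nabla h$, and there $A_3=0$ and $|H|\ls|\nabla^2h|$.

\subsection{Weighted norms}
From now on time is negative and the singular time is $0$. On $\Sigma$ or on $\R^2$, let $d$ be the distance from the origin and set
\[
\ell=\ell(t)=|t|^{1/4},\qquad \rho=(d^4+\ell^4)^{1/4}.
\]
Fix a small $\iota>0$. For real $k\geq0$, let $|f|_k(x,t)$ be the $C^k$ norm of $f(\cdot,t)$ on the ball of center $x$ and radius $\iota\rho$, where each derivative or H\"older seminorm of total order $j$ is multiplied by $\rho^j$. For $\kappa\in(0,1)$ put
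\[
\|\vphi\|_{\sigma,\kappa}=\sup\rho^{-\sigma}|\vphi|_{2+\kappa}+\sup_{x,\ t<s}\frac{|\vphi(x,s)-\vphi(x,t)|}{\rho(x,t)^{\sigma-2-\kappa}(s-t)^{(2+\kappa)/4}} .
\]
Interpolation in space shows that for $t<s<0$ and $d\geq\ell(t)$
\begin{equation}\label{timeincr}
|\vphi(x,s)-\vphi(x,t)|+d\,|\nabla\vphi(x,s)-\nabla\vphi(x,t)|\ls\|\vphi\|_{\sigma,\kappa}\,\ell(t)\,d^{\sigma-1}.
\end{equation}

We shall use the interior Schauder estimate of \cite{DZ}. Suppose that
\[
\pa_t\psi+\sum_{|i|,|j|\leq2}\pa^i(a_{ij}\pa^j\psi)=\sum_{|i|\leq2}\pa^if_i\qquad\text{in }B_2\times(-2,0),
\]
where the operator is uniformly parabolic, with coefficients measurable in time and bounded in $C^\kappa$ in space. Then, with the norms on the left taken on $B_1\times(-1,0)$,
\begin{equation}\label{schauder}
\sup_t\|\psi\|_{C^{2+\kappa}}+\sup_x\|\psi\|_{C^{(2+\kappa)/4}}\ls\|\psi\|_\infty+\sum_{|i|=2}\sup_t\|f_i\|_{C^\kappa}+\sum_{|i|<2}\|f_i\|_\infty .
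\end{equation}
(The terms with $|i|<2$ reduce to those with $|i|=2$ by solving a Poisson equation at each time.)

For a source $\fF=\Div\Div f_2+\Div f_1+f_0$ on $\Sigma\times[-T,0)$, with radial $f_j$, define
\[
[\fF]_{\sigma,\kappa}=\sup\big(\rho^{2-\sigma}|f_2|_\kappa+\rho^{3-\sigma}|f_1|+\rho^{4-\sigma}|f_0|\big),
\]
\begin{equation}\label{green}
\cG\fF(x,t)=\int_{-T}^t\big(e^{-(t-s)\Delta^2}\fF(s)\big)(x)\,ds-\int_{-T}^0\big(e^{s\Delta^2}\fF(s)\big)(0)\,ds .
\end{equation}
The last integral is a constant, so $(\pa_t+\Delta^2)\cG\fF=\fF$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lm:free}
Let $1<\sigma'<\sigma<2$ and $0<\kappa'<\kappa<1$. There is $\vartheta>0$ such that, uniformly in $T\leq1$,
\[
\|\cG\fF\|_{\sigma,\kappa}\ls[\fF]_{\sigma,\kappa},\qquad \|\cG\fF\|_{\sigma',\kappa'}\ls T^\vartheta[\fF]_{\sigma,\kappa}.
\]
\end{lemma}

\subsection{The plate model}
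In plane stress, the displacement $v(r)e_r$ produces the radial stress $\mathsf s_1=v'+\nu v/r$ and the hoop stress $\mathsf s_2=v/r+\nu v'$. A dot will denote $r\pa_r$. With $a=\dot v/v$, the energy density is
\[
q[v]=\frac{v^2}{r^2}\,W(a),\qquad W(a)=\tfrac12(1+2\nu a+a^2).
\]
The plate model for radial $h$ is the system
\begin{align}
\pa_th+\Delta^2h&=\Delta q[v],\label{plate1}\\
(rh\,\mathsf s_1)'&=h\,\mathsf s_2 .\label{plate2}
\end{align}
If $h,v>0$ and $p=\dot h/h$, then \eqref{plate2} is equivalent to
\begin{equation}\label{riccati}
\dot a=1-a^2-p(a+\nu).
\end{equation}
The system is invariant under $(h,v)\mapsto(ch,\sqrt c\,v)$. By \eqref{alpha}, $v=r^\alpha$ solves \eqref{plate2} when $h=r^\beta$.

\section{Self-similar rupture for the plate model}\label{sec:profile}

\subsection{Existence of profiles}

\begin{proposition}\label{prop:profile}
There are infinitely many pairs $(\Phi,U)$ with the following properties. The functions $\Phi(y)$ and $U(y)/y$ are positive, smooth radial functions on $\R^2$. As $y\to\infty$, $y^{-\beta}\Phi\to1$ and $y^{-\alpha}U\to U_\infty\in(0,\infty)$. The functions
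\[
\bar h=\ell^\beta\,\Phi(r/\ell),\qquad \bar v=\ell^\alpha\,U(r/\ell)
\]
solve \eqref{plate1}--\eqref{plate2} for $t<0$. Moreover, if $\bar q,\bar p,\bar a$ are the quantities $q,p,a$ of this solution, then for every $k$
\begin{gather}
\bar h\approx\rho^\beta,\qquad \bar v\approx r\rho^{\alpha-1},\qquad |\bar h|_k\ls\rho^\beta,\qquad |\bar q|_k\ls\rho^{\beta-2},\label{prof1}\\
|\bar h-r^\beta|_k\ls\ell^4r^{\beta-4},\qquad |\bar p-\beta|+|\bar a-\alpha|+\Big|\frac{\bar v}{U_\infty r^\alpha}-1\Big|\ls\frac{\ell^2}{r^2}\qquad\text{for }r\geq\ell.\label{prof2}
\end{gather}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} \emph{(A first order system)}
We must solve \eqref{plate2} for $(\Phi,U)$, together with
\begin{equation}\label{profeq}
\Delta\Phi=q[U]-M,\qquad \Delta M=\tfrac14(\dot\Phi-\beta\Phi),
\end{equation}
where now a dot, or $D$, denotes $y\pa_y$. In the variables $p=\dot\Phi/\Phi$, $a=\dot U/U$, $z=U^2/\Phi$, $m=y^2M/\Phi$ and $n=y^2\dot M/\Phi$, the equations are
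\begin{equation}\label{system}
\begin{gathered}
\dot p=zW(a)-p^2-m,\qquad \dot a=1-a^2-p(a+\nu),\qquad \dot z=z(2a-p),\\
\dot m=(2-p)m+n,\qquad \dot n=(2-p)n+\tfrac14y^4(p-\beta).
\end{gathered}
\end{equation}
Since $W(\alpha)=\omega^2$, there is the constant solution $(\beta,\alpha,z_*,0,0)$ with $z_*=\beta^2/\omega^2$. Put $\xi=(p-\beta,\,a-\alpha,\,\log(z/z_*))$. The linearization at $(\xi,m,n)=0$ is
\begin{equation}\label{linsys}
\dot\xi=L\xi-me_1,\qquad \dot m=(2-\beta)m+n,\qquad \dot n=(2-\beta)n+\tfrac14y^4\xi_1,
\end{equation}
where
\[
L=\begin{pmatrix}-2\beta&\beta&\beta^2\\ -\omega^2/\beta&-2\beta&0\\ -1&2&0\end{pmatrix},\qquad
\det(\zeta-L)=(\zeta+2\beta)\big((\zeta+\beta)^2+\omega^2\big).
\]
Let $\mathbf e$ be an eigenvector of $L$ for the eigenvalue $-\beta+i\omega$.

For $\e\geq0$ and $c_2\in\R$, multiply the right-hand side of the second equation of \eqref{profeq} by $\e^4$. Let $(\Phi_\e,U_\e,M_\e)$ solve the resulting system with $\Phi_\e(0)=U_\e'(0)=1$ and $M_\e(0)=\e^2c_2$. In terms of $V=U/y$, equation \eqref{plate2} reads
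\[
V''+\frac3yV'=-\frac{\Phi'}{y\Phi}\big((1+\nu)V+yV'\big).
\]
Thus the usual contraction argument for radial equations gives a unique local solution $(\Phi_\e,U_\e/y,M_\e)$ which is analytic in $y^2$. It depends continuously on $(\e,c_2)$. For $\e>0$ the functions
\begin{equation}\label{rescaled}
\Phi=\e^\beta\Phi_\e(y/\e),\qquad U=\e^\alpha U_\e(y/\e),\qquad M=\e^{\beta-2}M_\e(y/\e)
\end{equation}
solve the original equations.

\medskip
\noindent\textbf{Step 2.} \emph{(The steady state)}
Let $\e=0$, so that $M_0=0$. We claim that the solution is global and that, as $y\to\infty$,
\begin{equation}\label{spiral}
y^\beta\xi=\re(c_0y^{i\omega}\mathbf e)+o(1),\qquad y^{-\beta}\Phi_0\to\Phi_\infty\in(0,\infty),
\end{equation}
for some complex number $c_0\neq0$.

Differentiation shows that $\dot\Phi_0^2+\Phi_0(\dot U_0^2-U_0^2)$ is constant, hence zero. Moreover $\dot\Phi_0>0$, because $\Delta\Phi_0>0$. Therefore
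\begin{equation}\label{surface}
p=\sqrt{z(1-a^2)},\qquad |a|<1 .
\end{equation}
In particular $2a-p$ has the sign of $a-a_*(z)$, where $a_*(z)=\sqrt{z/(4+z)}$. From \eqref{system} and \eqref{surface} we get $2\dot p+z\dot a=(a+\nu)\dot z$. Hence
\[
\mathcal L=2p+z(a+\nu)-2\int_0^z(a_*(\tau)+\nu)\,d\tau\qquad\text{satisfies}\qquad \dot{\mathcal L}=2(a-a_*(z))\,\dot z\geq0 .
\]
The function $\mathcal L$ starts from $0$ at $y=0$ and is strictly increasing for small $y$. On the surface \eqref{surface} we have $\mathcal L\to0$ as $z\to0$, and $\mathcal L\leq-(1+\nu)z+o(z)$ as $z\to\infty$. So, away from $y=0$, $z$ stays in a compact subset of $(0,\infty)$, and the solution is global.

Along any orbit in the limit set, $\mathcal L$ is constant. There $z$ is constant and $p=2a=2a_*(z)>0$, and then $\dot a=0$ forces $a=\alpha$. Thus $\xi\to0$. The tangent plane to \eqref{surface} at $\xi=0$ is a real invariant plane of $L$, so it corresponds to the eigenvalues $-\beta\pm i\omega$. In a suitable complex coordinate $\zeta\neq0$ on the surface we therefore have $D\log\zeta=-\beta+i\omega+O(|\zeta|)$. The error is integrable with respect to $dy/y$, and \eqref{spiral} follows.

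\medskip
\noindent\textbf{Step 3.} \emph{(Solutions with power growth at infinity)}
Set $\varkappa=(y^4/4)^{1/3}$ and $Z=(\xi_1,m/\varkappa,n/\varkappa^2)$. Then \eqref{system} becomes
\begin{equation}\label{far}
\dot Z=\varkappa\,\mathsf JZ+\mathsf R(Z,\xi_2,\xi_3),\quad
\dot\xi_2=-2\beta\xi_2-\frac{\omega^2}\beta\xi_1-\xi_2(\xi_1+\xi_2),\quad \dot\xi_3=2\xi_2-\xi_1,
\end{equation}
where $\mathsf R$ is smooth, $\mathsf R(0)=0$, and $\mathsf JZ=(-Z_2,Z_3,Z_1)$. The matrix $\mathsf J$ is orthogonal, with eigenvalues $-1$ and $e^{\pm i\pi/3}$. On $[y_0,\infty)$ we use the norm
\begin{equation}\label{farnorm}
\sup_{y\geq y_0}\Big(\frac y{y_0}\big(|Z|+|\xi_2|\big)+|\xi_3|\Big).
\end{equation}
Write \eqref{far} in integral form. The two unstable components of $Z$ are integrated from infinity. The stable component, $\xi_2$ and $\xi_3$ are integrated from $y_0$. A bounded $\mathsf R$ contributes $O(\|\mathsf R\|_\infty/\varkappa(y))$ to $Z(y)$, hence $O(\|\mathsf R\|_\infty/\varkappa(y_0))$ to the norm. At the linear level $\xi_2$ is controlled by $Z$, and $\xi_3$ by $Z$ and $\xi_2$, with constants independent of $y_0$. So the linearized integral equations are uniquely solvable when $y_0$ is large. We fix such a $y_0$.

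By the implicit function theorem, the values at $y_0$ of the solutions with small norm \eqref{farnorm} form a smooth three-dimensional manifold $\mathcal M\subset\R^5$ through $0$. Its tangent space $T_0\mathcal M$ consists of the values at $y_0$ of the solutions of \eqref{linsys} with finite norm.

\medskip
\noindent\textbf{Step 4.} \emph{(Solutions regular at the origin)}
For the solution \eqref{rescaled} set
\[
\Xi=(\hat\xi,\hat m,\hat n)=\e^{-\beta}\big(y^\beta\xi,\ y^{\beta-2}m,\ y^{\beta-3}n\big).
\]
As long as $|\xi|\leq1$, and up to errors $O((\e/y)^\beta|\Xi|^2)$, it solves
\begin{equation}\label{near}
D\hat\xi=(L+\beta)\hat\xi-y^2\hat me_1,\qquad D\hat m=y\hat n,\qquad D\hat n=-\hat n+\tfrac14y\hat\xi_1 .
\end{equation}
This is \eqref{linsys} in the new variables. Its matrix is $\operatorname{diag}(L+\beta,0,-1)+O(y)$, so its forward propagator is uniformly bounded on $(0,y_0]$. For the same reason, for complex $c_1$ and real $c_2$ there is a unique solution $\Xi[c_1,c_2]$ of \eqref{near} equal to $(\re(c_1y^{i\omega}\mathbf e),c_2,0)+O(y)$ as $y\to0$. These form a three-dimensional space $\mathcal I$ of solutions of \eqref{linsys}.

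Fix a large $R$. At $y=R\e$ we have $\Xi\to(R^\beta\xi^0(R),\,c_2R^\beta/\Phi_0(R),\,0)$ as $\e\to0$, where $\xi^0$ is the solution of Step 2. Here we used that $M_\e-\e^2c_2$ and $\dot M_\e$ are $O(\e^4)$ on $[0,R]$. By \eqref{spiral} this limit is bounded uniformly in $R$. Since $\int_{R\e}^{y_0}(\e/y)^\beta\,dy/y\leq R^{-\beta}$, a continuity argument shows that the solution reaches $y_0$ with $\Xi$ bounded, and that the nonlinear terms contribute $O(R^{-\beta})$. We let first $\e\to0$ and then $R\to\infty$. By \eqref{spiral},
\begin{equation}\label{match}
\Xi(y_0)=\Xi[c_0\e^{-i\omega},\,c_2/\Phi_\infty](y_0)+o(1)\qquad\text{as }\e\to0,
\end{equation}
uniformly for bounded $c_2$.

\medskip
\noindent\textbf{Step 5.} \emph{(Transversality)}
We claim that $\mathcal I\cap T_0\mathcal M$ is a line whose nonzero elements have $c_1\neq0$. Given a solution of \eqref{linsys}, set $\phi=-y^\beta(\beta\xi_2+\beta^2\xi_3)/(\beta^2+\omega^2)$. A direct computation gives
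\begin{equation}\label{phi}
y^\beta\xi_1=(D-\beta)\phi,\qquad y^\beta m=-(D^2+\omega^2)\phi,\qquad y^\beta n=(D-2)(y^\beta m),
\end{equation}
\begin{equation}\label{hyper}
(D-2)^2(D^2+\omega^2)\phi+\tfrac14y^4(D-\beta)\phi=0 .
\end{equation}
Conversely, a solution of \eqref{hyper} determines a solution of \eqref{linsys} up to a multiple of
\begin{equation}\label{trivial}
\xi=y^{-2\beta}(0,\beta,-1),\qquad m=n=0 .
\end{equation}
For $S=\cos$ and $S=\sin$ define the real functions
\begin{gather*}
\phi_S(y)=\frac1{2\pi i}\int K_S(\zeta)\Big(\frac y4\Big)^{4\zeta}d\zeta,\\
K_S(\zeta)=\Gamma\big(\tfrac12-\zeta\big)^2\,\Gamma\big(\tfrac{i\omega}4-\zeta\big)\,\Gamma\big(-\tfrac{i\omega}4-\zeta\big)\,\Gamma\big(\zeta-\tfrac\beta4\big)\,S(\pi\zeta).
\end{gather*}
The contour is vertical outside a compact set. It leaves the poles of the last Gamma factor on its left and those of the other factors on its right. By Stirling's formula $K_S$ decays like $e^{-3\pi|\operatorname{Im}\zeta|/2}$ in vertical strips, up to a power. Moreover
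\[
\big(\zeta-\tfrac12\big)^2\big(\zeta^2+\tfrac{\omega^2}{16}\big)K_S(\zeta)+\big(\zeta-1-\tfrac\beta4\big)K_S(\zeta-1)=0 .
\]
The contour and its translate by $1$ separate the poles of the second term in the same way. Hence $\phi_S$ solves \eqref{hyper}. Moving the contour to $\re\zeta=(\beta-3)/4$ and to $\re\zeta=3/4$, we find
\begin{align*}
\phi_S&=\text{const}\cdot y^\beta+O(y^{\beta-3})&&\text{as }y\to\infty,\\
\phi_S&=\re(b_Sy^{i\omega})+y^2(b_S'\log y+b_S'')+O(y^3)&&\text{as }y\to0,
\end{align*}
and both expansions may be differentiated. Here $b_{\cos}\neq0$, since $\cos(i\pi\omega/4)\neq0$. The pole at $\zeta=1/2$ is simple for $S=\cos$ and double for $S=\sin$. So $b_{\cos}'=0$ and $b_{\sin}'\neq0$.

By the first expansion, \eqref{phi} and the equation for $\xi_2$, the solutions of \eqref{linsys} associated with $\phi_{\cos}$ and $\phi_{\sin}$ have finite norm \eqref{farnorm}. Together with \eqref{trivial} they are independent, so they span $T_0\mathcal M$. An element of $\mathcal I$ has $y^\beta m=O(y^2)$ as $y\to0$. If it also lies in $T_0\mathcal M$, its function $\phi$ must then be a multiple of $\phi_{\cos}$. Since \eqref{trivial} is not in $\mathcal I$, the intersection has dimension at most one. It has dimension exactly one because both spaces are three-dimensional subspaces of $\R^5$. Finally $\phi_{\cos}$ does not tend to $0$ as $y\to0$, so $c_1\neq0$. This proves the claim.

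\medskip
\noindent\textbf{Step 6.} \emph{(Conclusion)}
Write $\mathcal M=\{\mathcal F=0\}$ near $0$, where $\mathcal F$ is a submersion into $\R^2$. Let $\mathcal A(c_1,c_2)$ be the restriction of $d\mathcal F(0)$ to $\mathcal I$. By Step 5 the kernel of $\mathcal A$ is a line which crosses the cylinder $|c_1|=|c_0|$ transversally. Hence the map $(\tau,c_2)\mapsto\mathcal A(c_0e^{i\tau},c_2/\Phi_\infty)$ has a nondegenerate zero $(\tau^*,c_2^*)$. Put $\tau=-\omega\log\e$. By \eqref{match}, the continuous map $(\tau,c_2)\mapsto\e^{-\beta}\mathcal F((\xi,m,n)(y_0))$ differs from the previous one by $o(1)$ as $\tau\to\infty$. By degree theory it has a zero near $(\tau^*+2\pi j,c_2^*)$ for every large integer $j$.

Each zero gives a global positive solution which is smooth at the origin and has finite norm \eqref{farnorm}. In particular $y^{-\beta}\Phi$ and $y^{-\alpha}U$ have positive limits. We make the first limit equal to $1$ by the invariance $(\Phi,U)\mapsto(c\Phi,\sqrt c\,U)$. Since $\int_{R\e}^\infty|\xi_1|\,dy/y$ is bounded uniformly in $j$, we then have $\Phi(0)\approx\e^\beta$. So there are infinitely many distinct profiles.

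For $r\leq2\ell$ the bounds \eqref{prof1} follow from scaling. Since $p,a,z$ are bounded, we have everywhere the first two bounds, as well as $|\bar h|_1\ls\rho^\beta$ and $|\bar q|_1\ls\rho^{\beta-2}$. Now apply in turn \eqref{schauder} to \eqref{plate1} and its derivatives, and \eqref{riccati} to $\bar a$. This gives \eqref{prof1} for all $k$, and hence $|\pa_t\bar h|_k\ls\rho^{\beta-4}$. Integrating up to $t=0$, where $\bar h=r^\beta$, we get the first bound in \eqref{prof2}. In particular $\xi_1=O(y^{-4})$. As $2\beta>2$, the second equation in \eqref{far} gives $\xi_2=O(y^{-2})$, and the rest of \eqref{prof2} follows.
\end{proof}

\subsection{The linearized equation}
From now on a profile is fixed. Equation \eqref{plate2} determines $v$ only up to a factor, so the linearization of $q$ depends on a normalization. We choose one at infinity.

Let $\vphi$ be radial on $\R^2$ and put $g=\vphi/\bar h$. At each time define
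\begin{align}
b(r)&=-\frac1{\bar h\bar v^2}\int_0^r\bar h\bar v^2(\bar a+\nu)\,g'\,dr,\label{defb}\\
l(r)&=-\frac{b+(\alpha+\nu)g}{2\beta}+\frac1{2\beta}\int_r^\infty\big((2\bar a+\bar p-2\beta)b+(\bar a-\alpha)\dot g\big)\frac{dr}r,\label{defl}\\
\cQ\vphi&=2\bar q\,l+\frac{\bar v^2}{r^2}(\bar a+\nu)\,b .\nonumber
\end{align}
Then $\dot b=-(2\bar a+\bar p)b-(\bar a+\nu)\dot g$ and $\dot l=b$. So $b$, $l$ and $\cQ\vphi$ are the variations of $a$, $\log v$ and $q$.

\begin{lemma}\label{lm:ode}
Let $0<\gamma\leq\theta$.
\begin{itemize}
\item[(i)] At each fixed time, $\sup\rho^{2-\beta-\gamma}|\cQ\vphi|_1\ls\sup\rho^{-\beta-\gamma}|\vphi|_1$.
\item[(ii)] Let $T\leq1$ and $\|\vphi\|_{\beta+\gamma,1/8}\leq\delta$ on $\R^2\times[-T,0)$, with $\delta$ small. Let $v(\cdot,t)$ be the solution of \eqref{plate2} on $B_3$ with $h=\bar h+\vphi$ which is regular at $0$ and satisfies $\log(v/\bar v)=l$ at $r=\ell^{1/2}$. Then $|\log(v/\bar v)|+|a-\bar a|\ls\delta$ on $B_3$, and
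\begin{equation}\label{quadr}
|q[v]-\bar q-\cQ\vphi|_1\ls\delta^2\rho^{\beta+\gamma-2}\qquad\text{on }B_2 .
\end{equation}
Moreover, for $t<s<0$ and $R=\ell(t)^{1/2}$,
\begin{equation}\label{vtime}
\Big|\frac{v(R,s)}{v(R,t)}-1\Big|\ls\delta^2\ell(t)^\gamma+\ell(t)^{1/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose $|\vphi|_1\leq\rho^{\beta+\gamma}$, so that $|g|_1\ls\rho^\gamma$. Since $\bar h\bar v^2\approx r^2\rho^{2\beta-2}$, we get $|b|/r+|b'|\ls\rho^{\gamma-1}$. By \eqref{prof2} the integral in \eqref{defl} is $O(\ell^2\rho^{\gamma-2})$. Thus $|b|_1+|l|_1\ls\rho^\gamma$, which gives (i).

(ii) Put $\tilde b=a-\bar a$ and $\tilde p=\dot g/(1+g)$. By \eqref{riccati},
\[
r\tilde b'=-(2\bar a+\bar p)\tilde b-(\bar a+\nu)\tilde p-\tilde b(\tilde b+\tilde p).
\]
Integrate with the factor $\bar h\bar v^2$. For small $\delta$ we obtain a contraction in the norm $\sup_{B_3}|\tilde b|/(r\rho^{\gamma-1})$, and the solution satisfies
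\[
|\tilde b-b|/r+|(\tilde b-b)'|\ls\delta^2\rho^{2\gamma-1}.
\]
Integrating from $r=\ell^{1/2}$ we find
\begin{equation}\label{logv}
|\log(v/\bar v)-l|\ls\delta^2(\rho^{2\gamma}+\ell^\gamma)\ls\delta^2\rho^\gamma .
\end{equation}
Now \eqref{quadr} follows by expanding $q[v]=v^2W(a)/r^2$.

For \eqref{vtime} write $\ell=\ell(t)$. By \eqref{prof2}, \eqref{defb}, \eqref{defl} and \eqref{logv}, at both times $t$ and $s$ we have
\begin{gather*}
\log v(R)=\log(U_\infty R^\alpha)-\frac{b(R)+(\alpha+\nu)g(R)}{2\beta}+O\Big(\delta^2\ell^\gamma+\frac{\ell^2}{R^2}\Big),\\
b(R)=-\frac{\alpha+\nu}{R^{2\beta}}\int_\ell^Rr^{2\beta}g'\,dr+O\Big(\frac{\ell^2}{R^2}\Big).
\end{gather*}
By \eqref{timeincr} and \eqref{prof2}, for $\ell\leq r\leq1$ the functions $g$ and $rg'$ change by $O(\ell/r)$ between the two times. So $g(R)$ and $b(R)$ change by $O(\ell/R)=O(\ell^{1/2})$.
\end{proof}

In the next lemma no initial value is prescribed. This is how the unstable modes are removed.

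\begin{lemma}\label{lm:linear}
For all $\gamma\in(0,\theta)$ outside a countable set the following holds. Let $f$ be radial on $\R^2\times(-\infty,0)$, measurable in time, with $|f|_1\leq\rho^{\beta+\gamma-2}$. Then
\begin{equation}\label{lineq}
\pa_t\psi+\Delta^2\psi=\Delta(\cQ\psi+f)\qquad\text{in }\R^2\times(-\infty,0)
\end{equation}
has a unique radial solution with $\sup\rho^{-\beta-\gamma}|\psi|_1<\infty$, and $\|\psi\|_{\beta+\gamma,1/8}\ls1$.
\end{lemma}

\begin{proof}
Let $\la x\ra=(1+|x|^2)^{1/2}$. Let $\cX$ be the space of radial $C^1$ functions on $\R^2$ with norm $\sup\la x\ra^{-\beta-\theta}(|\psi|+\la x\ra|\nabla\psi|)$. The operator $e^{-\tau\Delta^2}$ is the convolution with a rescaled Schwartz function, so it is uniformly bounded on $\cX$ for $\tau\leq1$. By Lemma~\ref{lm:ode}(i) and $\beta+\theta<2$, the operator $\cQ$ maps $\cX$ to $L^\infty$, uniformly for $t\in[-1,-1/16]$. Moreover $e^{-\tau\Delta^2}\Delta$ maps $L^\infty$ to $C^{3/2}(\R^2)$ with norm $O(\tau^{-7/8})$, and $C^{3/2}(\R^2)$ embeds compactly in $\cX$. So Duhamel's formula solves the Cauchy problem for \eqref{lineq} in $\cX$ on this time interval.

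For $f=0$ the equation is invariant under parabolic dilations. In this case define
\[
\cS:\ \psi(\cdot,-1)\mapsto2^\beta\psi(\cdot/2,-1/16).
\]
By the above, $\cS$ differs by a compact operator from the corresponding operator $\cS_0$ of $\pa_t+\Delta^2$. We have
\[
\cS_0^j\psi(x)=2^{j\beta}\big(e^{-(1-16^{-j})\Delta^2}\psi\big)(2^{-j}x).
\]
Cut this function off at $|x|\approx2^j$. The inner part defines a compact operator, and the outer part has norm $O(2^{-j\theta})$. So the essential spectral radius of $\cS$ is at most $2^{-\theta}$, and the spectrum of $\cS$ is countable outside the disc of that radius. We take any $\gamma\in(0,\theta)$ such that the spectrum misses the circle of radius $2^{-\gamma}$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle.

For $j\in\mathbb Z$ put $\psi_j=2^{j\beta}\psi(2^{-j}\cdot,-16^{-j})$. Then \eqref{lineq} amounts to $\psi_{j+1}=\cS\psi_j+f_j$, where $f_j$ is determined by $f$ and $\|f_j\|_\cX\ls2^{-j\gamma}$. The only solution with $\sup_j2^{j\gamma}\|\psi_j\|_\cX<\infty$ is
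\[
\psi_j=\sum_{i<j}\cS^{j-1-i}\Pi_-f_i-\sum_{i\geq j}\cS^{j-1-i}\Pi_+f_i .
\]
This proves uniqueness. It also gives a solution with $|\psi|_1\ls\ell^{\gamma-\theta}\rho^{\beta+\theta}$, and hence $|\cQ\psi+f|\ls\ell^{\gamma-\theta}\rho^{\beta+\theta-2}$.

We now show that $|\psi|+\rho|\nabla\psi|\ls\rho^{\beta+\gamma}$. By scaling we may assume $\rho(x,t)=1$. If $|x|\leq1/2$, then $\ell\approx1$ and there is nothing to prove. Otherwise use Duhamel's formula from time $-1$. Outside $B_{1/4}$ the function $\cQ\psi+f$ is $O(|s|^{(\gamma-\theta)/4})$ at time $s$. This part contributes at most
\[
C\int_{-1}^t(t-s)^{-3/4}|s|^{(\gamma-\theta)/4}\,ds\ls1 .
\]
On $B_{1/4}$ the same function is $O(|s|^{(\beta+\gamma-2)/4})$, which is integrable in $s$, and the derivatives of the kernel are bounded at distance at least $1/4$. This proves the bound. Lemma~\ref{lm:ode}(i) and \eqref{schauder} complete the proof.
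\end{proof}

\section{The elastic equilibrium in a thin ligament}\label{sec:thin}

There is no time variable in this section, and $\ell\in[0,1]$ is a parameter. We fix $K\geq1$ and let $c>0$ be small depending on $K$.

\begin{definition}
A triple $(h,v,\ell)$ is \emph{admissible} if $h$ is a radial function on $\Sigma$, of class $C^2$ where $\rho>0$, if $v$ solves \eqref{plate2} on $(0,3]$, and if
\[
h\geq K^{-1}c\rho^\beta,\qquad |h|_2\leq Kc\rho^\beta,\qquad v/r\geq K^{-1}\rho^{\alpha-1},\qquad v/r+|v'|\leq K\rho^{\alpha-1}.
\]
\end{definition}

In this case $|h'|\ls\epsilon(r):=cr\rho^{\beta-2}$ on $B_4$. The function $\epsilon$ is increasing, with $\epsilon(r/2)\leq2^{1-\beta}\epsilon(r)$. For symmetric fields set
\[
\la u,\psi\ra_R=\int_{P_R}\C E(u):E(\psi)\,dx,\qquad \|u\|_R^2=\la u,u\ra_R .
\]
A symmetric $u\in H^1(P_R)$ is an \emph{equilibrium in $P_R$} if $\la u,\psi\ra_R=0$ for all symmetric $\psi\in H^1(P_R)$ vanishing near $r=R$. By averaging, the identity then holds also for nonsymmetric $\psi$. We compare equilibria with the plane stress field
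\[
\hat v=v\,e_r-\frac\nu{1-\nu}\,x_3\Big(v'+\frac vr\Big)e_3,\qquad\text{and we set}\quad N(R)=\|\hat v\|_R .
\]

\begin{theorem}\label{thm:thin}
There is $C_*=C_*(K)$ such that the following holds for all small $c$, with $R_*=C_*c\,\ell^\beta\leq\ell$. Let $(h,v,\ell)$ be admissible, let $u$ be an equilibrium in $P_3$, and put $\Lambda=\|u\|_3/N(3)$. Then
\[
k=k(u):=\lim_{R\downarrow R_*}\frac{\la u,\hat v\ra_R}{N(R)^2}
\]
exists, $|k|\ls\Lambda$, and
\begin{equation}\label{thin1}
\|u-k\hat v\|_R\ls\Lambda\,\epsilon(R)N(R)\qquad\text{for }R_*<R\leq5/2 .
\end{equation}
If $\ell>0$, the function $Q=Q(E(u))(x',h(x'))$ satisfies
\begin{equation}\label{thin2}
|Q-k^2q[v]|_{1/4}\ls\Lambda^2\rho^{\beta+\theta-2}\qquad\text{on }B_2 .
\end{equation}
The constants do not depend on $c$ or $\ell$.
\end{theorem}

\begin{proof}
For $R>R_*$ we have $h(R)/R\ls c+1/C_*$. We make this ratio small by choosing first $C_*$ and then $c$.

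\medskip
\noindent\textbf{Step 1.} \emph{(Inequalities for symmetric fields)}
Let $R>R_*$, and let $\mathcal R$ be the ring $P_R\setminus P_{R-h(R)}$. Both $P_R$ and $\mathcal R$ are unions, with bounded overlap, of uniformly Lipschitz cells of diameter comparable to $h$ which are invariant under $x_3\mapsto-x_3$. If $\psi$ is symmetric, the skew part of $\nabla\psi$ has zero mean on each cell. Indeed its horizontal block vanishes and its other entries are odd in $x_3$. Korn's inequality on the cells thus gives
\begin{equation}\label{korn}
\|\nabla\psi\|_{L^2}\ls\|E(\psi)\|_{L^2}\qquad\text{on $P_R$ and on $\mathcal R$.}
\end{equation}
Let $\psi^\sharp(r)$ be the average of $\psi_r$ over $|x_3|<h(r)$. We also have
\begin{equation}\label{hardy}
\|\psi/\rho\|_{L^2(P_R)}\ls\|\psi\|_R,\qquad \sup_{[R/2,R]}|\psi^\sharp|^2\ls\frac{\|\psi\|_R^2}{h(R)} .
\end{equation}
The first inequality holds because $|\psi_r|/r\leq|\nabla\psi|$ and $\psi_3$ is odd. The second is the one-dimensional Sobolev inequality, since $|\psi^\sharp|/r+|(\psi^\sharp)'|$ is controlled by the vertical average of $|\nabla\psi|$. When $\ell=0$, the first inequality shows that fields vanishing near the origin are dense.

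\medskip
\noindent\textbf{Step 2.} \emph{(The error of the plane stress field)}
Equation \eqref{plate2} gives
\[
(v'+v/r)'=-\frac{h'}h\,\mathsf s_1,\qquad \big(r^2(v'-v/r)\big)'=-r^2\,\frac{h'}h\,\mathsf s_1 .
\]
Let $E_0$ be the diagonal part of $E(\hat v)$ in the cylindrical frame. Then $\C E_0=\operatorname{diag}(\mathsf s_1,\mathsf s_2,0)$ and $Q(E_0)=q[v]$. Moreover $|E_0|\approx\rho^{\alpha-1}$ and, by the two identities above, $|\nabla E_0|\ls\rho^{\alpha-2}$. By \eqref{plate2} the matrix field
\[
\mathsf S=\C E_0+x_3\frac{h'}h\,\mathsf s_1\,e_r\otimes e_3
\]
has zero divergence, and it annihilates the normal on $x_3=\pm h$. Setting $Y=\C E(\hat v)-\mathsf S$, we obtain
\begin{equation}\label{resid}
\la\hat v,\psi\ra_R=\int_{P_R}Y:\nabla\psi\,dx\qquad\text{for all $\psi$ vanishing near $r=R$.}
\end{equation}
Both $Y$ and $E(\hat v)-E_0$ are constant linear functions of $(x_3/h)\,\mathsf s_1\nabla h$. So both satisfy the bounds
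\begin{equation}\label{Ybound}
|Y|\ls\epsilon(r)\rho^{\alpha-1},\qquad |Y|+h|\nabla Y|\ls\frac h\rho\,\rho^{\alpha-1}.
\end{equation}
In particular
\begin{equation}\label{Nsize}
N(R)^2\approx cR^2\rho(R)^{2\beta-2}\approx h(R)v(R)^2,\qquad \|Y\|_{L^2(P_R)}\ls\epsilon(R)N(R).
\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{(Decay of the excess)}
Put $k_R=\la u,\hat v\ra_R/N(R)^2$ and
\[
\mathcal E(R)=\|u-k_R\hat v\|_R=\min_{\tau\in\R}\|u-\tau\hat v\|_R .
\]
The function $\mathcal E$ is nondecreasing. Fix $R\in(R_*,3]$ and let $R'=R-h(R)$ and $z=u-k_R\hat v$. Choose $\tau$ so that the radial component of $z-\tau\hat v$ has zero mean on $\mathcal R$. By \eqref{hardy} and \eqref{Nsize}, $|\tau|N(R)\ls\mathcal E(R)$.

Let $\eta(r)$ be a cut-off function equal to $1$ for $r\leq R'$ and to $0$ near $R$, with $|\eta'|\ls1/h(R)$. Set $\psi_1=\eta(z-\tau\hat v)$ and $\psi_2=(1-\eta)(z-\tau\hat v)$. The Poincar\'e inequality in the meridian section of $\mathcal R$ and \eqref{korn} give $\|\psi_1\|_R+\|\psi_2\|_R\ls\mathcal E(R)$. Since $\la z,\hat v\ra_R=0$ and $\la u,\psi_1\ra_R=0$, we deduce from \eqref{resid} that
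\[
\mathcal E(R)^2=\la z,\psi_1\ra_R+\la z,\psi_2\ra_R\ls\big(|k_R|\epsilon(R)N(R)+\|E(z)\|_{L^2(\mathcal R)}\big)\mathcal E(R).
\]
Also $\|E(z)\|_{L^2(\mathcal R)}^2\ls\mathcal E(R)^2-\mathcal E(R')^2$. Hence there is $\vartheta=\vartheta(K)<1$ with
\[
\mathcal E(R')^2\leq\vartheta\,\mathcal E(R)^2+Ck_R^2\,\epsilon(R)^2N(R)^2 .
\]

We iterate this along $R_0=3$, $R_{j+1}=R_j-h(R_j)$. We have $\epsilon^2N^2\approx c^3R^4\rho^{4\beta-6}$, and the latter function decreases in one step at most by the factor $(1-h(R_j)/R_j)^6$, which is close to $1$. Thus $e_j=\mathcal E(R_j)^2/(c^3R_j^4\rho(R_j)^{4\beta-6})$ satisfies
\[
e_{j+1}\leq\tfrac{1+\vartheta}2\,e_j+Ck_{R_j}^2,\qquad e_0\ls\Lambda^2c^{-2}.
\]
At least $1/(Cc)$ steps are needed to reach $R=5/2$, and this absorbs the factor $c^{-2}$. Therefore
\[
\mathcal E(R)\ls\epsilon(R)N(R)\Big(\Lambda+\sup_{R\leq s\leq3}|k_s|\Big)\qquad\text{for }R_*<R\leq5/2 .
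\]
For $R/2\leq s\leq R$ we have $|k_s-k_R|\leq\mathcal E(R)/N(s)\ls\mathcal E(R)/N(R)$. Also $|k_s|\ls\Lambda$ for $s\geq5/2$. Summing over dyadic radii we get
\[
\sup_{R\leq s\leq3}|k_s|\leq C\Lambda+Cc\sup_{R\leq s\leq3}|k_s| .
\]
So $|k_R|\ls\Lambda$ if $c$ is small. The same summation now shows that $k$ exists and that $|k_R-k|\ls\Lambda\epsilon(R)$. This proves \eqref{thin1}.

\medskip
\noindent\textbf{Step 4.} \emph{(The pointwise estimate)}
Consider a cell of diameter comparable to $h$ at distance $r\leq9/4$ from the axis. It lies in some $P_R$ with $R\approx\max\{r,R_*\}$ and $\rho(R)\approx\rho(r)$. This $P_R$ contains at least $R/(Ch)$ disjoint rotated copies of the cell. By symmetry and \eqref{thin1}, the mean of $|E(u-k\hat v)|^2$ on the cell is at most
\[
C\,\frac1{h^3}\,\frac hR\,\Lambda^2c^3R^4\rho^{4\beta-6}\ls\Lambda^2\,\frac h\rho\,\rho^{2\alpha-2}.
\]
Rescale the cell to unit size. Its upper and lower faces are then bounded in $C^2$, and $u-k\hat v$ solves a traction problem with datum $-kY$, by \eqref{resid}. We apply the Schauder estimates for this problem and use \eqref{Ybound}. They bound the rescaled $C^{1/4}$ norm of $E(u)-kE_0$, on a smaller cell, by $C\Lambda(h/\rho)^{1/2}\rho^{\alpha-1}$. Passing from the scale $h$ to the scale $\rho$ costs a factor $(\rho/h)^{1/4}$. Thus, on the upper face,
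\[
|E(u)-kE_0|_{1/4}\ls\Lambda(h/\rho)^{1/4}\rho^{\alpha-1}\ls\Lambda\rho^{\alpha-1+\theta}.
\]
Since $|E_0|_1\ls\rho^{\alpha-1}$, this gives \eqref{thin2}.
\end{proof}

Let $\mathcal W$ be the space of smooth symmetric vector fields on $\pa\Om$. For fixed $c$, the sets $D_h\setminus\overline{P_2}$ are connected and uniformly Lipschitz. So the argument of Step 1 gives Korn's inequality for symmetric fields on all of $D_h$, uniformly over admissible triples. For $w\in\mathcal W$ let $u^w$ minimize the elastic energy in $D_h$ among symmetric fields equal to $w$ on $\pa\Om$. Its energy is bounded in terms of $w$. If $\ell>0$, then $u^w$ is the solution of \eqref{lame} with $w_0=w$.

Fix a positive smooth radial function $h_*$ on $\Sigma\setminus\{0\}$ with $h_*=r^\beta$ on $B_4$. We take $K$ so large that $(ch_*,U_\infty r^\alpha,0)$ is admissible, and for this triple we set $k_*(w)=k(u^w)$. The next lemma says that some load reaches the tip of the cusp.

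\begin{lemma}\label{lm:load}
If $c$ is small, the linear functional $k_*$ on $\mathcal W$ is not zero.
\end{lemma}

\begin{proof}
We first find an equilibrium $u$ in $P_4$ with $k(u)\neq0$. For the present triple, \eqref{resid} and \eqref{Nsize} hold up to $R=4$. Let the symmetric field $z$ solve $\la z,\psi\ra_4=\int_{P_4}Y:\nabla\psi$ for all symmetric $\psi\in H^1(P_4)$. Then $\|z\|_4\ls cN(4)$, and $u=\hat v-z$ is an equilibrium with $\Lambda\ls1$. By \eqref{thin1} with $R=2$ we get $k(u)=1+O(c)\neq0$.

Now we use Runge's duality argument. Write $D=D_{ch_*}$, and let $\la\cdot,\cdot\ra$ be the elastic scalar product on $D$. By the Hahn--Banach theorem, $k$ extends from equilibria in $P_3$ to all symmetric fields, with $|k(\psi)|\leq C\|\psi\|_3$. Let $\zeta$ be the symmetric field vanishing on $\pa\Om$ such that $\la\zeta,\psi\ra=k(\psi)$ for all symmetric $\psi$ vanishing on $\pa\Om$.

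Suppose $k_*=0$. Since $\la\zeta,u^w\ra=0$, the identity also holds for $\psi=u^w$, for every $w\in\mathcal W$. So $\zeta$ has zero displacement and zero traction on $\pa\Om$, and its extension by zero solves the Lam\'e system across $\pa\Om$. By analyticity, $\zeta=0$ on the connected set $D\setminus\overline{P_3}$. Take a cut-off function $\eta$ equal to $1$ on $P_3$ and vanishing outside $P_{7/2}$. Then
\[
k(u)=k(\eta u)=\la\zeta,\eta u\ra=\la\zeta,u\ra_4=0,
\]
because $u$ is an equilibrium in $P_4$. This is a contradiction.
\end{proof}

Finally we estimate how $k$ depends on the shape.

\begin{lemma}\label{lm:compare}
Let $(h_i,v_i,\ell_i)$, $i=1,2$, be admissible, with $\ell:=\ell_1>0$ and $\ell_2\leq\ell$. Let $w\in\mathcal W$, let $u_i$ be the field $u^w$ in $D_{h_i}$, and put $k_i=k(u_i)$. Assume that for some $\delta\in[0,1]$
\[
|h_1-h_2|+d\,|\nabla(h_1-h_2)|\leq K(\delta+\ell/d)\,d^\beta\qquad\text{where }d\geq\ell .
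\]
Then there is $C=C(K,c,w)$ such that
\[
|k_1v_1(R)-k_2v_2(R)|\leq CR^\alpha\big((\delta+\ell)R^{-\beta}+R^{\beta-1}\big)\qquad\text{for }2\ell\leq R\leq1 .
\]
\end{lemma}

\begin{proof}
In this proof constants depend on $K,c,w$. Define $\Psi(X(x,\varsigma))=X(x,\varsigma h_1(x)/h_2(x))$ for $0\leq\varsigma<h_2(x)$. Extend $\Psi$ by reflection, and by the identity outside the two layers. It is a uniformly bi-Lipschitz map of $D_{h_2}\setminus P_\ell$ onto $D_{h_1}\setminus P_\ell$. Moreover $|\nabla\Psi-I|\ls\varpi$, where $\varpi=\delta+\ell/r$ in $P_1$ and $\varpi=\delta+\ell$ elsewhere.

By Theorem~\ref{thm:thin}, $\|u_i\|_s\ls s^\beta$ for $\ell\leq s\leq2$. Since $\beta>1$, a dyadic sum gives
\[
\|\varpi\nabla u_1\|_{L^2(D_{h_1}\setminus P_\ell)}\ls\delta+\ell .
\]
Let $\eta$ be a cut-off function vanishing on $P_\ell$ and equal to $1$ outside $P_{2\ell}$. By \eqref{hardy}, $\|\nabla((1-\eta)u_i)\|_{L^2}\ls\ell^\beta$. Set $z=(\eta u_1)\circ\Psi-\eta u_2$. Test the equation of $u_2$ with $z$ and that of $u_1$ with $z\circ\Psi^{-1}$. Changing variables and subtracting, we get
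\[
\int_{D_{h_2}}\C E(z):E(z)\,dx\ls(\ell^\beta+\delta+\ell)\,\|\nabla z\|_{L^2}.
\]
So $\|\nabla z\|_{L^2}\ls\delta+\ell$ by Korn's inequality. The map $\Psi$ preserves vertical averages, and hence \eqref{hardy} gives $|u_1^\sharp(R)-u_2^\sharp(R)|\ls(\delta+\ell)R^{-\alpha}$. On the other hand, \eqref{thin1}, \eqref{hardy} and \eqref{Nsize} give $|u_i^\sharp(R)-k_iv_i(R)|\ls R^{\alpha+\beta-1}$. The conclusion follows.
\end{proof}

\section{Finite time blow-up for the surface diffusion flow with elasticity}\label{sec:main}

We can now state the main result. Recall that the singular time is $t=0$.

\begin{theorem}\label{main}
Assume \eqref{beta}, and let $(\Phi,U)$ be any profile given by Proposition~\ref{prop:profile}. There is $\gamma>0$ such that the following holds for every sufficiently small $c>0$. Let $w\in\mathcal W$ satisfy $k_*(w)\neq0$; such $w$ exist by Lemma~\ref{lm:load}. Then there are a multiple $w_0$ of $w$, a time $T>0$, and a smooth positive function $h$ on $\Sigma\times[-T,0)$ such that $F_t=F_{h(\cdot,t)}$ solves \eqref{lame}--\eqref{flow} and has the following properties.
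\begin{itemize}
\item[(i)] On $B_2\times[-T,0)$,
\[
|h-c\bar h|_2\leq C\rho^{\beta+\gamma},\qquad |Q-c\bar q|\leq C\rho^{\beta+\gamma-2}.
\]
In particular $\ell^{-\beta}h(\ell\,\cdot,t)\to c\,\Phi$ in $C^2_{\rm loc}(\R^2)$ as $t\uparrow0$.
\item[(ii)] Curvature and stress blow up:
\begin{align*}
\lim_{t\uparrow0}|t|^{\frac{2-\beta}4}\max_{\pa F_t}|B_{F_t}|&=c\max_{\R^2}|\nabla^2\Phi|\in(0,\infty),\\
\lim_{t\uparrow0}|t|^{\frac{2-\beta}4}\max_{\pa F_t}Q(E(u_{F_t}))&=c\max_{\R^2}q[U]\in(0,\infty).
\end{align*}
\item[(iii)] The functions $h(\cdot,t)$ are bounded in $C^{1,\beta-1}(\Sigma)$. As $t\uparrow0$ they converge in $C^\infty_{\rm loc}(\Sigma\setminus\{0\})$ to a function which is positive on $\Sigma\setminus\{0\}$ and equals $c\,r^\beta(1+O(r^\gamma))$ near the origin.
\end{itemize}
\end{theorem}

\begin{remark}\label{rm:origin}
The singularity is not a mere collision of two smooth surfaces, since each limit surface fails to be $C^2$. It is also due to the elastic term. Indeed, if $w_0=0$ the two surfaces evolve independently by a flow which is well posed for $C^{1,\kappa}$ data \cite{LSS}, and the bound in (iii) would allow each of them to be continued smoothly. Note also that $|B_{F_t}|^2\leq Cd^{2\beta-4}$ is uniformly integrable, whereas the integral of the squared curvature diverges at the pinch-off of \cite{Wh}. Finally, by the scale invariance of \eqref{flow}, such solutions exist in a ball of any radius.
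\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\gamma\in(0,\theta)$ as in Lemma~\ref{lm:linear}. We choose first $c$, then $w$, then a small $\delta$, and finally a small $T$. The letter $C_0$ denotes constants independent of all four. The letter $C$ denotes constants that may depend on $c$ and $w$, but not on $\delta$ or $T$. We normalize $w$ by $k_*(w)=1$.

\medskip
\noindent\textbf{Step 1.} \emph{(The unknown)}
Let $\mathcal K$ be the set of radial functions $\vphi_0$ on $\Sigma\times[-T,0)$ with $\|\vphi_0\|_{\beta+\gamma,1/8}\leq\delta$. It is convex, and it is compact for locally uniform convergence. Fix a radial $\chi\in C_c^\infty(B_4;[0,1])$ with $\chi=1$ on $B_3$. Given $\vphi_0\in\mathcal K$, let $\vphi_1$ be the solution of \eqref{lineq} with $f=\cQ(\chi\vphi_0)$ for $t\geq-T$ and $f=0$ for $t<-T$. For $t\geq-T$ set
\[
\vphi=\chi\vphi_0+\vphi_1\quad\text{on }\R^2,\qquad
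h=c\big((1-\chi)h_*+\chi(\bar h+\vphi_1)+\vphi_0\big)\quad\text{on }\Sigma .
\]
By Lemmas~\ref{lm:ode} and~\ref{lm:linear},
\begin{equation}\label{phi1}
\|\vphi_1\|_{\beta+\gamma,1/8}+\|\vphi\|_{\beta+\gamma,1/8}\leq C_0\delta,\qquad
(\pa_t+\Delta^2)(\bar h+\vphi_1)=\Delta\tilde q,\quad\text{where }\tilde q=\bar q+\cQ\vphi .
\end{equation}
On $B_3$ we have $h=c(\bar h+\vphi)$. Let $v$ be given by Lemma~\ref{lm:ode}(ii). For small $\delta$ the triples $(h(\cdot,t),v(\cdot,t),\ell(t))$ are admissible, with $K$ independent of $c$, $\delta$ and $T$. Let $u_t$ be the field $u^w$ in $D_{h(\cdot,t)}$, and put $k(t)=k(u_t)$.

\medskip
\noindent\textbf{Step 2.} \emph{(The size of the load)}
By \eqref{prof2} and \eqref{phi1}, Lemma~\ref{lm:compare} applies to the triple at time $t$ and to $(ch_*,U_\infty r^\alpha,0)$. Moreover $v(R,t)=U_\infty R^\alpha(1+O(\delta+\ell^2/R^2))$. So for $2\ell\leq R\leq1$
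\[
|k(t)-1|\leq C\big((\delta+\ell)R^{-\beta}+R^{\beta-1}\big).
\]
Choosing $R$ small, and then $\delta$ and $T$ small, we get $|k(t)-1|\leq1/2$ for all $t$.

Next let $t<s<0$. By \eqref{timeincr} and \eqref{prof2}, the triples at times $t$ and $s$ satisfy the assumption of Lemma~\ref{lm:compare} with $0$ in place of $\delta$. We apply the lemma with $R=\ell(t)^{1/2}$ and use \eqref{vtime}. Writing $\ell=\ell(t)$, we obtain
\begin{equation}\label{kcauchy}
|k(t)-k(s)|\leq C\big(\delta^2\ell^\gamma+\ell^{\frac12}+\ell^{1-\frac\beta2}+\ell^{\frac{\beta-1}2}\big)\leq C\big(\delta^2+T^{\frac{\theta-\gamma}4}\big)\ell^\gamma .
\end{equation}
Hence $k(t)$ has a limit $k_0\in[1/2,3/2]$ as $t\uparrow0$. We choose the time-independent load
\[
w_0=\frac{\sqrt c}{k_0}\,w .
\]
Let $Q$ be the corresponding energy density on $\pa F_{h(\cdot,t)}$, pulled back to $\Sigma$. On $B_2$ we write
\begin{equation}\label{split}
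\frac Qc-\tilde q=f_{\rm I}+f_{\rm II},\qquad f_{\rm I}=\frac{k(t)^2}{k_0^2}\,q[v]-\tilde q,\qquad f_{\rm II}=\frac Qc-\frac{k(t)^2}{k_0^2}\,q[v].
\end{equation}
By \eqref{quadr}, \eqref{kcauchy} and \eqref{thin2},
\begin{equation}\label{f12}
|f_{\rm I}|_1\leq C\big(\delta^2+T^{\frac{\theta-\gamma}4}\big)\rho^{\beta+\gamma-2},\qquad |f_{\rm II}|_{1/4}\leq C\rho^{\beta+\theta-2}.
\end{equation}
On $\Sigma\setminus B_1$ the usual elliptic Schauder estimates give $|Q|_{1/4}\leq C$. In particular $|Q|_{1/4}\leq C\rho^{\beta-2}$ on all of $\Sigma$.

\medskip
\noindent\textbf{Step 3.} \emph{(The fixed point map)}
By \eqref{phi1}, $h$ solves \eqref{heq} if and only if $(\pa_t+\Delta^2)\vphi_0=\fF$, where
\begin{align*}
\fF={}&\Delta\Big(\frac Qc-\chi\tilde q\Big)+\frac1c\Div\Div\big(A_1[\nabla^2h]+QA_2+A_3\big)+\frac1c\Div\big((H-Q)\Div A\big)\\
&+[\Delta,\chi]\tilde q-[\Delta^2,\chi](\bar h+\vphi_1)-\Delta^2\big((1-\chi)h_*\big).
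\end{align*}
We show that $\vphi_0\mapsto\cG\fF$ maps $\mathcal K$ into itself. Take a radial $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$. Write $\fF=\fF_{\rm I}+\fF_{\rm II}$, where
\[
\fF_{\rm I}=\Delta(\eta f_{\rm I})+\Div\Div A_1[\nabla^2(\vphi_0+\chi\vphi_1)].
\]
Since $A_1$ vanishes at $(x,0,0)$, we have $|A_1|_1\leq C_0c\rho^{\beta-1}$. Therefore
\[
[\fF_{\rm I}]_{\beta+\gamma,1/8}\leq C_0c\,\delta+C\big(\delta^2+T^{\frac{\theta-\gamma}4}\big).
\]

The remaining terms are more regular and less singular: we claim that $[\fF_{\rm II}]_{\beta+\theta,1/4}\leq C$. On $B_1$ they are $\Delta f_{\rm II}$, which is covered by \eqref{f12}, and terms controlled by
\[
|A_1[\nabla^2\bar h]|_{1/4}+|QA_2|_{1/4}\leq C\rho^{2\beta-3},\qquad |(H-Q)\Div A|\leq C\rho^{2\beta-4}.
\]
These bounds suffice because $\theta\leq\beta-1$. Outside $B_1$ the weights play no role. There the terms coming from the first line of $\fF$ have the form $\Div\Div f_2+\Div f_1$, with $f_2$ bounded in $C^{1/4}$ and $f_1$ bounded. The second line vanishes on $B_3$. It involves at most one derivative of $\tilde q$ and three of $\vphi_1$, so it has the form $\Div f_1+f_0$ with $f_1,f_0$ bounded. This proves the claim.

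Lemma~\ref{lm:free} now gives, for some $\vartheta>0$,
\[
\|\cG\fF\|_{\beta+\gamma,1/8}\leq C_0c\,\delta+C\delta^2+CT^\vartheta\leq\delta,
\]
provided $c$, $\delta$ and $T$ are chosen small in this order.

\medskip
\noindent\textbf{Step 4.} \emph{(Continuity)}
Let $\vphi_0^j\to\vphi_0$ in $\mathcal K$. By the uniform bounds, the convergence holds in $C^2(\Sigma)$ at each time. By dominated convergence in \eqref{defb} and \eqref{defl}, every limit point of $\vphi_1^j$ solves the same equation as $\vphi_1$, with the same bounds. So it equals $\vphi_1$, by the uniqueness in Lemma~\ref{lm:linear}.

Thus at each time $h^j\to h$ in $C^2(\Sigma)$. Hence the elastic equilibria converge in $C^1$ up to the boundary, after pull-back, and $k^j(t)\to k(t)$. Since \eqref{kcauchy} is uniform in $j$, we also have $k_0^j\to k_0$. So the tensors defining $\fF^j$ converge uniformly at each time. Dominated convergence in \eqref{green} gives $\cG\fF^j\to\cG\fF$ pointwise, and therefore in the compact set $\mathcal K$. By the Schauder--Tychonoff theorem the map has a fixed point.

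\medskip
\noindent\textbf{Step 5.} \emph{(Conclusion)}
For the fixed point, $h$ is a distributional solution of \eqref{heq0} with $h\approx c\rho^\beta$. By Lemma~\ref{lm:smooth} it is smooth for $t>-T$. By the same lemma, its spatial derivatives and those of $\pa_th$ are bounded on compact subsets of $\Sigma\setminus\{0\}$, uniformly for $t\in[-T/2,0)$. We replace $T$ by $T/2$.

Statement (i) follows from \eqref{phi1}, \eqref{split}, \eqref{f12} and Lemma~\ref{lm:ode}(i). On $B_2$ the errors in (i) for $\nabla^2h$ and for $Q$ are $O(\ell^{\beta+\gamma-2})$. Moreover
\[
\big||B_{F_t}|-|\nabla^2h|\big|\leq C|\nabla h|\,|\nabla^2h|\leq C\rho^{\beta+\gamma-2}\leq C\ell^{\beta+\gamma-2}.
\]
Outside $B_2$ curvature and stress are bounded. Since $\nabla^2\bar h=\ell^{\beta-2}(\nabla^2\Phi)(\cdot/\ell)$ and $\bar q=\ell^{\beta-2}q[U](\cdot/\ell)$, this proves (ii). Finally, the bound $|\nabla^2h|\leq Cd^{\beta-2}$ and $\nabla h(0,t)=0$ give the $C^{1,\beta-1}$ estimate. The shape of the limit in (iii) follows from (i) and \eqref{prof2}.
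\end{proof}

\section{Appendix: technical lemmas}

\begin{proof}[Proof of Lemma~\ref{lm:free}]
The classical kernel bounds for parabolic equations \cite{Ei} give on $\Sigma$
\[
\|\nabla^ie^{-\tau\Delta^2}\Div^jf\|_\infty\ls\tau^{-(i+j)/4}\|f\|_\infty\qquad\text{for }0<\tau\leq1 .
\]
Assume $[\fF]_{\sigma,\kappa}=1$, and extend $\fF$ by zero to $t<-T$. Then $\|f_j(s)\|_\infty\leq|s|^{(\sigma-4+j)/4}$ for $j=0,1,2$. For $s<t\leq0$ we have $t-s\leq|s|$, and so
\begin{equation}\label{kernel}
\|\nabla^ie^{-(t-s)\Delta^2}\fF(s)\|_\infty\ls(t-s)^{\frac{\sigma-i}4-1}.
\end{equation}
In particular the integrals in \eqref{green} converge, and $|\cG\fF|\ls T^{\sigma/4}$.

Fix $(x,t)$, let $\rho=\rho(x,t)$, and split both integrals at $s=-2\rho^4$. By \eqref{kernel} with $i=0$, the later times contribute $O(\rho^\sigma)$. The earlier times contribute $\psi(x,t)-\psi(0,0)$, where $\psi$ is a radial solution of $\pa_t\psi+\Delta^2\psi=0$ on $\Sigma\times[-\rho^4,0]$. By \eqref{kernel} with $i=2$ and $i=4$, we have $|\nabla^2\psi|\ls\rho^{\sigma-2}$ and $|\pa_t\psi|\ls\rho^{\sigma-4}$. Since $\nabla\psi$ vanishes at the origin, this contribution is also $O(\rho^\sigma)$. Thus $|\cG\fF|\ls\rho^\sigma$, and \eqref{schauder} on cylinders of radius $\iota\rho$ gives the first estimate.

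We also have
\[
\rho^{-\sigma'}|\cG\fF|\ls\rho^{-\sigma'}\min\{\rho,T^{1/4}\}^\sigma\leq T^{(\sigma-\sigma')/4}.
\]
The second estimate follows by interpolating, on the same cylinders, between this bound and the first estimate.
\end{proof}

\begin{lemma}\label{lm:smooth}
Let $h>0$ be a continuous distributional solution of \eqref{heq0} on $\Sigma\times(t_0,t_1)$, bounded in $C^{2+\kappa}(\Sigma)$ locally in time. Then $h$ is smooth. The bounds on the spatial derivatives of $h$ and $\pa_th$ at a point depend only on the load, and on the $C^{2+\kappa}$ norm and the infimum of $h$ in a backward parabolic neighborhood of that point.
\end{lemma}

\begin{proof}
Suppose $h$ is locally bounded in $C^{j+\kappa}$ for some $j\geq2$. The local elliptic estimates for \eqref{lame} and the energy bound show that $Q$ is locally bounded in $C^{j-1+\kappa}$. In local coordinates \eqref{heq} has the form
\[
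\pa_th+\pa^2\big(\mathsf a(x,h,\nabla h)\,\pa^2h\big)=\pa^2f_2+\pa f_1+f_0,
\]
where $\mathsf a$ is smooth and uniformly elliptic, $f_2$ is bounded in $C^{j-1+\kappa}$, and $f_1,f_0$ are bounded in $C^{j-2+\kappa}$. Let $\psi$ be a spatial difference quotient of a derivative of $h$ of order $j-2$. It solves
\[
\pa_t\psi+\pa^2(\mathsf a\,\pa^2\psi)=\sum_{|i|\leq2}\pa^i\tilde f_i,
\]
with $\tilde f_i$ bounded in $C^\kappa$ independently of the increment. By \eqref{schauder}, $h$ is locally bounded in $C^{j+1+\kappa}$. By induction all spatial derivatives of $h$ are locally bounded, and by the equation so are those of $\pa_th$.

Finally, pull \eqref{lame} back to a fixed domain. The implicit function theorem shows that $h\mapsto Q$ is smooth from the small positive functions in $C^{j+1+\kappa}(\Sigma)$ to $C^{j+\kappa}(\Sigma)$. Differentiating \eqref{heq0} repeatedly in time then shows that $h$ is smooth.
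\end{proof}

\end{document}
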